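\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\tr}{tr}

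\begin{document}

\title{Almost reducibility and the spectral dichotomy for one-frequency cocycles in smooth and ultradifferentiable classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:}
We prove Avila's spectral dichotomy for generic potentials in $C^\infty$ and in ultradifferentiable classes, with no smallness or largeness assumption. For almost every frequency and phase, the spectrum splits into a compact part which is almost reducible and absolutely continuous, and a compact part with positive Lyapunov exponent and Anderson localization. The main step is a stability theorem. Over a Brjuno rotation, an analytic cocycle with simple top exponent has a $C^r$ neighbourhood where this exponent is H\"older continuous and exponential large deviation estimates hold, with an optimal threshold for $r$ given by the acceleration. Over a Diophantine rotation we prove the same stability for \emph{every} smooth potential, at almost every energy with positive exponent.

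\section{Introduction}

\subsection{Presentation of the results}

Let $\T=\R/\Z$, let $\alpha$ be irrational and let $A:\T\to M_m(\C)$ be continuous. The iterates of the cocycle $(\alpha,A)$ are $A_N(x)=A(x+(N-1)\alpha)\cdots A(x)$. Its Lyapunov exponents $L=L_1\geq\dots\geq L_m\geq-\infty$ are given by
\[
L^p:=L_1+\dots+L_p=\lim_{N\to\infty}\frac1N\int_\T\log\|\wedge^pA_N(x)\|\,dx ,
\]
and we put $L_{m+1}=-\infty$. The main example comes from the Schr\"odinger operator on $\ell^2(\Z)$:
\[
(H_{V,\alpha,x}\psi)(k)=\psi(k+1)+\psi(k-1)+V(x+k\alpha)\psi(k),\qquad
S_E^V=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.
\]
The spectrum $\Sigma$ does not depend on $x$, and we write $L(E)=L(\alpha,S_E^V)$.

An $SL(2,\R)$-cocycle is \emph{$C^l$-almost reducible} if there are analytic maps $Z_j:\R/2\Z\to SL(2,\R)$ such that $Z_j(\cdot+\alpha)^{-1}AZ_j$ converges in $C^l$ to a constant. Chatal and Chavaudret \cite{CC} proved almost reducibility for ultradifferentiable systems close to a constant. We ask what happens far from constants.

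For analytic potentials the answer is Avila's spectral dichotomy \cite{A1,A2}: typically, each energy is either almost reducible or has a positive exponent, and the two regimes are separated by gaps. For smooth potentials the exponent can be discontinuous, and its positivity is not an open property \cite{WY1,WY2}. We show that the dichotomy holds generically all the same.

\bigskip
\textbf{Regularity:} Throughout, $\cX$ is either $C^\infty(\T,\R)$ or one of the spaces used in \cite{CC},
\[
U_{\Lambda,\varrho}=\Big\{V:\T\to\R:\ \sum_k|\hat V(k)|e^{2\pi\varrho\Lambda(|k|)}<\infty\Big\},
\]
where $\varrho>0$ and $\Lambda$ is increasing and subadditive, with $\Lambda(t)/\log t\to\infty$. All Gevrey exponents are allowed. For non-integer $r$, $C^r$ is the H\"older space.

\bigskip
\textbf{Arithmetic condition:} Let $\Psi:[1,\infty)\to[1,\infty)$ be continuous, strictly increasing and unbounded, and assume the Brjuno--R\"ussmann condition $\int_1^\infty t^{-2}\log\Psi(t)\,dt<\infty$. We set
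\[
BR(\Psi)=\{\alpha\in(0,1):\ \operatorname{dist}(j\alpha,\Z)\geq1/\Psi(j)\text{ for all }j\geq1\}.
\]
Every Brjuno number of $(0,1)$ lies in such a set. The choice $\Psi(t)=t^\tau/\kappa$, with $\tau>1$, gives the Diophantine set $DC(\kappa,\tau)$.

\begin{theorem}\label{thm:dichotomy}
\begin{enumerate}
\item Let $\alpha$ be Diophantine and $l\in\N$. For $V$ in an open and dense subset of $\cX$, the spectrum is the disjoint union of two compact sets $\Sigma_0$ and $\Sigma_+$, one of which may be empty, such that:
\begin{itemize}
\item[(a)] for $E\in\Sigma_0$, $L(E)=0$ and $(\alpha,S_E^V)$ is $C^l$-almost reducible; for almost every $x$, the spectrum of $H_{V,\alpha,x}$ in $\Sigma_0$ is purely absolutely continuous;
\item[(b)] $L$ is continuous on $\R$, and it is positive and H\"older continuous near $\Sigma_+$.
\end{itemize}
\item For $V$ in a dense $G_\delta$ subset of $\cX$ and almost every $\alpha$, this conclusion holds for every $l$, and moreover:
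\begin{itemize}
\item[(c)] for almost every $x$, the spectrum of $H_{V,\alpha,x}$ in $\Sigma_+$ is pure point, with exponentially decaying eigenfunctions.
\end{itemize}
In particular $H_{V,\alpha,x}$ has no singular continuous spectrum for almost every $(\alpha,x)$.
\end{enumerate}
\end{theorem}

The new input concerns positive exponents, and is expressed by the following notion.

\begin{definition}\label{def:stable}
Let $r>1$, $\alpha\in BR(\Psi)$ and $A\in C^r(\T,M_m(\C))$ with $L_1>L_2$. We call $(\alpha,A)$ \emph{$C^r$-stable} if for every $\eps>0$ there are $c,C>0$ and a neighbourhood $\mathcal U$ of $(\alpha,A)$ in $BR(\Psi)\times C^r$ such that, for all $(\alpha',A'),(\alpha',A'')\in\mathcal U$ and $N\geq1$,
\begin{gather}
\operatorname{Leb}\Big\{x:\ \Big|\frac1N\log\|A'_N(x)\|-L(\alpha,A)\Big|>\eps\Big\}\leq Ce^{-cN},\label{eq:LDT}\\
|L(\alpha',A')-L(\alpha',A'')|\leq C\|A'-A''\|_{C^0}^{1/r}.\label{eq:holder}
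\end{gather}
\end{definition}

By Kingman's theorem, \eqref{eq:LDT} implies $|L(\alpha',A')-L(\alpha,A)|\leq\eps$.

If $A$ is analytic and $L>-\infty$, the function $y\mapsto L(\alpha,A(\cdot+iy))$ is convex. We define the \emph{total acceleration} $\acc(\alpha,A)$ as the jump of its derivative at $0$, divided by $2\pi$. For $SL(2,\R)$-cocycles it is twice the acceleration of \cite{A1}.

\begin{theorem}\label{thm:analytic}
Let $\alpha\in BR(\Psi)$ and let $A:\T\to M_m(\C)$ be analytic.
\begin{enumerate}
\item If $L_1>L_2$, then $(\alpha,A)$ is $C^r$-stable for every real $r>\max(1,\acc(\alpha,A))$.
\item In all cases, the functions $L_1,\dots,L_m$ on $BR(\Psi)\times C^\infty(\T,M_m(\C))$ are continuous at $(\alpha,A)$.
\end{enumerate}
\end{theorem}

For instance, the almost Mathieu cocycle has total acceleration at most $2$ \cite{A1}. So, for every $\lambda>1$ and $r>2$, a $C^r$-small perturbation of $2\lambda\cos2\pi x$ has a positive exponent at all energies.

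\begin{remark}
The threshold and the H\"older exponent are optimal, up to the endpoint, in the class of matrix cocycles. For $m=1$ and $A=\sin^{2q}\pi x$ we have $\acc=2q$. If $r<2q$, then $A$ is a $C^r$ limit of functions vanishing near $0$, for which $L=-\infty$. Moreover $L(\alpha,A+t)-L(\alpha,A)\geq ct^{1/2q}$ for small $t>0$.
\end{remark}

The last result needs no genericity and no analytic model.

\begin{theorem}\label{thm:ae}
Let $\alpha\in DC(\kappa,\tau)$ and $V\in C^\infty(\T,\R)$. For Lebesgue almost every $E$ with $L(E)>0$, the cocycle $(\alpha,S_E^V)$ is $C^r$-stable for some finite $r$.
\end{theorem}

Thus, for every smooth potential, $\{L>0\}$ coincides up to a null set with an open set on which $L$ is locally H\"older. Since $L$ is nonnegative and upper semicontinuous, it is continuous at almost every energy, jointly in $E$ and $V\in C^\infty$.

\subsection{Discussion}

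In the analytic topology, continuity of the exponents is due to Bourgain and Jitomirskaya \cite{BJ} and to Avila, Jitomirskaya and Sadel \cite{AJS}. Large deviations, H\"older continuity and localization go back to \cite{BG,GS1}. The H\"older exponent was related to the degree of the potential in \cite{GS2}, and to the acceleration in \cite{HS}.

Continuity extends to Gevrey classes of exponent less than $2$; see \cite{K,CGYZ} and the recent paper \cite{W}. It fails in $C^\infty$ \cite{WY1} and for Gevrey exponents larger than $2$ \cite{GWYZ}. Xu and Zhang \cite{XZ} have shown that it can fail as a function of the energy, for a fixed Gevrey potential. By Theorem \ref{thm:dichotomy} such potentials are nowhere dense, and by Theorem \ref{thm:ae} their energies of discontinuity form a null set.

The positive results that we know of for non-uniformly hyperbolic cocycles of class $C^r$ or $C^\infty$ require special structure. They assume monotonicity \cite{AK}, or a large coupling together with a cosine-like shape \cite{S,FSW,WZ}, or a large coupling together with an exclusion of parameters \cite{Ch,Bj}. Avila \cite{A3} proved that positive exponents are dense in $C^\infty$; Corollary \ref{cor:dense} gives an open dense set. In $C^0$ the generic behaviour is the opposite one: the exponent vanishes outside uniform hyperbolicity \cite{Bo}, and the spectrum is singular continuous \cite{AD,BD}.

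Theorem \ref{thm:dichotomy} uses Avila's theorems for analytic potentials and the local theory of \cite{CCYZ,CG}, which are recalled in Section \ref{sec:final}. Theorems \ref{thm:analytic} and \ref{thm:ae} use neither. We treat one frequency only, and we obtain almost reducibility in the $C^l$ topologies, not in the norm of $U_{\Lambda,\varrho}$.

\subsection{Comments on the proof}

We approximate the cocycle by trigonometric polynomials $B_k$, controlled on strips of width $h_k\to0$. This is classical in KAM theory \cite{Z}, and was used for Lyapunov exponents in \cite{K}. The usual bound on the Riesz mass of $\log\|(B_k)_Q\|$ is $Q/h_k$, and this loss is what confines the method to Gevrey classes. We show instead that a bound $DQ$, with $D$ independent of $k$, passes from each approximation to the next:
\[
\begin{array}{c}\text{deviations and}\\ \text{mass of }B_k\end{array}
\xrightarrow{\text{Lemma \ref{lem:key}}}
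\begin{array}{c}\text{finer deviations}\\ \text{for }B_k\end{array}
\xrightarrow{\text{Lemma \ref{lem:transfer}}}
\begin{array}{c}\text{deviations}\\ \text{for }B_{k+1}\end{array}
\xrightarrow{\text{Lemmas \ref{lem:affine}, \ref{lem:sens}}}
\begin{array}{c}\text{mass of}\\ B_{k+1}.\end{array}
\]

In the first arrow, a short product is placed inside a product of length $Q$, in about $Q$ different positions. Averaging over the positions turns the total mass $DQ$ into a mass about $D$ in each small disc. The short product then has the sublevel sets of a polynomial of degree $D$. A related count of zeros along orbits is used for analytic potentials in \cite{GS2,HS}.

The other two arrows rely on a form of the avalanche principle of \cite{GS1}. The losses are summable by the Brjuno--R\"ussmann condition, through the series which controls the loss of regularity in \cite{CC}. Sections \ref{sec:analytic} and \ref{sec:ae} start the induction in our two cases.

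\section{Notations}

We write $|X|$ for Lebesgue measure, $\|\cdot\|$ for the operator norm and $\|\cdot\|_0$ for the supremum norm on $\T$. The open disc in $\C/\Z$ is $\DD(z,R)$, and $\langle W\rangle_{z,R}$ is the mean of $W$ over it. We put $B^y=B(\cdot+iy)$ and $\Delta_hf=f(h)+f(-h)-2f(0)$.

For a cocycle $F$ and integers $a\leq b$, let $F_{[a,b)}(x)=F_{b-a}(x+a\alpha)$ and
\[
u^F_{[a,b)}=\max\big(\log\|F_{[a,b)}\|,\,-(b-a)\big),\qquad u^F_N=u^F_{[0,N)},\qquad \ell^F_N=\int_\T u_N^F .
\]
Then $u_{[a,c)}\leq u_{[a,b)}+u_{[b,c)}$, and $u_N/N\to\max(L,-1)$ in $L^1$.

If $B$ is holomorphic, $u_N^B$ is continuous and subharmonic. Let $\mu_N$ be its Riesz measure and $\ell^B_N(y)=\ell_N^{B^y}$. The second derivative of $\ell_N^B$ is $2\pi$ times the image of $\mu_N$ under $\im$, so
\begin{equation}\label{eq:mass}
\Delta_h\ell_N^B=2\pi\int(h-|\im\zeta|)_+\,d\mu_N(\zeta).
\end{equation}
In particular $h^{-1}\Delta_h\ell^B_N$ is nonnegative and nondecreasing in $h$.

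Fix a smooth even function $\chi$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $J_hF(z)=\sum_k\chi(hk)\hat F(k)e^{2\pi ikz}$. The inequalities of Jackson and Bernstein give, for $|y|\leq h'\leq h\leq1$,
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|J_hF-F\|_0+\|(J_{h'}F)^y-(J_hF)^y\|_0\leq C_rh^r\|F\|_{C^r},\\
\|(J_{h'}F)^y-F\|_0\leq Ch'\|F\|_{C^1}.
\end{gathered}
\end{equation}

If $L^p(\alpha,A)<\lambda$, unique ergodicity gives an $N$ with $\|\wedge^pA_N\|_0<e^{\lambda N}$ \cite{F}. Hence there is $C_0\geq1$ such that every $(\alpha',F)$ which is $C^0$-close to $(\alpha,A)$ satisfies
\begin{equation}\label{eq:upper}
\|\wedge^pF_N\|_0\leq C_0e^{\lambda N}\qquad(N\geq0).
\end{equation}

\begin{lemma}\label{lem:potential}
Let $R<1/2$. Let $W$ be continuous and subharmonic near the strip $S=\{|\im\zeta-y|\leq R\}$, with Riesz measure $\nu$. For $\im z=y$ put
\[
\Phi_R(z)=\int_{\DD(z,R)}\log\frac R{|z-\zeta|}\,d\nu(\zeta)=\int_0^R\nu(\DD(z,t))\frac{dt}t .
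\]
Then $W(z)\geq\langle W\rangle_{z,R}-\Phi_R(z)$. If $0<D'<D''$ and $\nu(\DD(z,R))\leq D'$ for all such $z$, then
\[
\int_\T\big(e^{\Phi_R(x+iy)/D''}-1\big)\,dx\leq C(D',D'')\,R\,\nu(S).
\]
\end{lemma}

\begin{proof}
By Jensen's formula, $W(z)+\Phi_R(z)$ is the mean of $W$ on $\partial\DD(z,R)$, which is at least $\langle W\rangle_{z,R}$. The measure $\nu/D'$ has mass at most $1$ on the disc. So convexity of the exponential gives
\[
e^{\Phi_R(z)/D''}\leq1+\frac1{D'}\int_{\DD(z,R)}\Big(\frac R{|z-\zeta|}\Big)^{D'/D''}d\nu(\zeta).
\]
It remains to integrate in $x$, using $D'/D''<1$.
\end{proof}

\section{Tame cocycles}

To a large number $s$ we attach a width and a length:
\[
h=h(s)=e^{-s+\sqrt s},\qquad Q=Q(s)=\big\lfloor\min\big(s^2,\Psi^{-1}(e^{s/2})\big)\big\rfloor .
\]

\begin{lemma}\label{lem:brjuno}
The integral $\int^\infty ds/\Psi^{-1}(e^s)$ converges. If $\beta>0$ and $s_k=(1+\beta)^ks_0$, then $\sum_ks_k/Q(s_k)\to0$ as $s_0\to\infty$. In particular $s/Q(s)\to0$.
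\end{lemma}

\begin{proof}
Write $1/\Psi^{-1}(e^s)=\int_{\{\log\Psi(t)>s\}}t^{-2}dt$ and apply Fubini's theorem. This proves the first claim, hence $\int^\infty ds/Q(s)<\infty$. As $Q$ is nondecreasing, the sum is at most $\frac{1+\beta}\beta\int_{s_0/(1+\beta)}^\infty ds/Q(s)$.
\end{proof}

\begin{definition}
Let $\alpha\in BR(\Psi)$ and $A\in C^\infty(\T,M_m(\C))$ with $L_1>L_2$. Multiply $A$ by $e^{-L(\alpha,A)}$, so that $L_1=0$. We call $(\alpha,A)$ \emph{tame of order $D\geq1$} if for every $\eps>0$ there are arbitrarily large $s$ for which $B=J_hA$ satisfies:
\begin{itemize}
\item[(T1)] the set of $z$ with $|\im z|\leq h$ such that $u_N^B(z)<-Ds-\eps N$ for some $N\leq Q$ has area at most $he^{-s}$;
\item[(T2)] $\Delta_h\ell^B_Q\leq2\pi DhQ$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:tame}
A tame cocycle of order $D$ is $C^r$-stable for every $r>D$.
\end{theorem}

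The proof occupies the next four sections.

\section{Choice of parameters}

Let $(\alpha,A)$ be tame of order $D$, normalized by $L_1=0$, and let $r>D$. Fix $g\in(0,1]$ with $L_2<-g$, and numbers
\[
D<D_1<D_2<D_3<K<r .
\]
Fix $\eta\in(0,\frac14)$ with $D_1\leq(1-\eta)(1-2\eta)D_2$. Define $\beta$ and $M$, and take any $\eps$, as follows:
\[
\beta=\min\Big(1,\frac{r-K}{2K+2}\Big),\qquad M=\frac{20r}g,\qquad
0<100\eps M\leq\min\big(1,\ r-K,\ (K-D_3)\beta\big).
\]
By \eqref{eq:upper} there is $C_0$ such that all cocycles close to $(\alpha,A)$ satisfy
\begin{equation}\label{eq:class}
\|F_N\|_0\leq C_0e^{\eps N},\qquad\|\wedge^2F_N\|_0\leq C_0e^{-gN}\qquad(N\geq0).
\end{equation}

In Sections \ref{sec:av} and \ref{sec:key}, $\alpha$ denotes any element of $BR(\Psi)$, and $\cC$ is the set of continuous $F$ satisfying \eqref{eq:class}. The number $s$ is assumed large in terms of $\Psi$ and of the constants above, and the constants $C$ depend only on these data.

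We put $n=\lceil Ms\rceil$ and $s_+=(1+\beta)s$, and we let $n_+,h_+,Q_+$ be the values attached to $s_+$. Our choices give
\begin{align}
h^r&\leq\exp\big(-(K+1)s_++s-8\eps n_+\big),\label{eq:par1}\\
Ks+8\eps n+D_3(\beta s+2\sqrt s)&\leq Ks_+-4\eps n_+ .\label{eq:par2}
\end{align}
Note also that $n_+/Q\to0$, and that $|u^F_N|\leq N$ for $F\in\cC$ and $N\geq n$.

\begin{definition}
Let
\[
\cE(F;a,\gamma,P)=\{x\in\T:\ u_N^F(x)<-a-\gamma N\text{ for some }1\leq N\leq P\}.
\]
We say that $F$ satisfies $LD(s,\gamma)$ if $|\cE(F;Ks,\gamma,P)|\leq Pe^{-s}$ for every integer $P\geq1$.
\end{definition}

\section{Avalanche estimates}\label{sec:av}

An interval $I\subset\Z$ is \emph{regular} for $F$ at $x$ if $\|F_{[a,b)}(x)\|\geq e^{-2rs}$ whenever $[a,b)\subset I$ and $n\leq b-a\leq2n$. Since $Ks+4\eps n+1<2rs<n$, this is the case if $x+j\alpha\notin\cE(F;Ks,2\eps,2n)$ for all $j\in I$.

\begin{lemma}\label{lem:AP}
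Let $F\in\cC$ and let $I$ be regular at $x$. If $[a,c)\subset I$ and $a\leq b\leq c-n$, then at $x$
\begin{equation}\label{eq:AP}
\big|u_{[a,c)}-u_{[a,b+n)}-u_{[b,c)}+u_{[b,b+n)}\big|\leq e^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\theta=e^{-2rs}$ and $U=e^s$. Products of length at most $2n$ have norm at most $U$. Write
\[
X=F_{[b+n,c)},\qquad Z=F_{[b,b+n)},\qquad Y=F_{[a,b)}.
\]
The second singular value $\sigma$ of $Z$ is at most $C_0e^{-gn}/\theta$, so $12\sigma U^3\theta^{-2}\leq e^{-2s}$. There is a rank one matrix $Z_1$ with $\|Z_1\|=\|Z\|$ and $\|Z-Z_1\|=\sigma$. It satisfies $\|XZ_1Y\|\|Z_1\|=\|XZ_1\|\|Z_1Y\|$, whence
\begin{equation}\label{eq:rank1}
\Big|\,\|XZY\|-\frac{\|XZ\|\|ZY\|}{\|Z\|}\Big|\leq3\sigma\|X\|\|Y\| .
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\|F_{[a,c)}\|\geq\frac\theta{2U}\|F_{[a+k,c)}\|\qquad\text{if }[a,c)\subset I,\quad c-a\geq n,\quad1\leq k\leq n.
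\end{equation}
This is clear when $c-a\leq2n$. Otherwise we argue by induction on $c-a$ and take $b=a+k$. The induction hypothesis for $[b,c)$ gives $\|X\|\leq2U\theta^{-1}\|XZ\|$. Also $\|ZY\|\geq\theta$ and $\|Y\|,\|Z\|\leq U$. So \eqref{eq:rank1} yields
\[
\|XZY\|\geq\|XZ\|\Big(\frac\theta U-\frac{6\sigma U^2}\theta\Big)\geq\frac\theta{2U}\|XZ\|,
\]
which proves the claim. The same argument applies at the right end of the interval.

For general $a,b,c$ we therefore have $\|X\|\|Y\|\leq(2U/\theta)^2\|XZ\|\|ZY\|$. The relative error in \eqref{eq:rank1} is then at most $12\sigma U^3\theta^{-2}\leq e^{-2s}$. This proves \eqref{eq:AP} for the logarithms of the norms. Finally, $\theta/2U\geq e^{-n}$, so iterating \eqref{eq:claim} shows that $u_{[a,c)}=\log\|F_{[a,c)}\|$ on all subintervals of $I$ of length at least $n$.
\end{proof}

If $[0,N)$ is regular and $N\geq n$, we sum \eqref{eq:AP} over the triples $(j,j+1,N)$ and get
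\begin{equation}\label{eq:slide}
\Big|u_N-u_{[N-n,N)}-\sum_{j=0}^{N-n-1}\big(u_{[j,j+n+1)}-u_{[j+1,j+n+1)}\big)\Big|\leq Ne^{-s}.
\end{equation}

\begin{lemma}\label{lem:affine}
If $F\in\cC$ satisfies $LD(s,2\eps)$, then for all $N\geq n$,
\[
\big|\ell^F_N-\ell^F_n-(N-n)(\ell^F_{n+1}-\ell^F_n)\big|\leq CN^4e^{-s}.
\]
\end{lemma}

\begin{proof}
Integrate \eqref{eq:slide}. The set where $[0,N)$ is not regular has measure at most $2nNe^{-s}$. On that set the left-hand side of \eqref{eq:slide} is at most $CN^2$.
\end{proof}

For $F,G\in\cC$, telescoping gives $\|F_N-G_N\|_0\leq NC_0^2e^{\eps N}\|F-G\|_0$. Suppose that $N\leq2n$, that $\log\|F_N(x)\|\geq-a-2\eps N$, and that $\|F-G\|_0e^{a+7\eps n}\leq1$. Then
\begin{equation}\label{eq:compare}
|u_N^F(x)-u_N^G(x)|\leq\|F-G\|_0\,e^{a+7\eps n}.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $F,G\in\cC$, $0\leq\gamma\leq2\eps$ and $2n\leq P\leq s^2$. If
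\[
|\cE(F;Ks-4\eps n,\gamma,P)|\leq e^{-s}\qquad\text{and}\qquad\|F-G\|_0\leq e^{-Ks-8\eps n},
\]
then $G$ satisfies $LD(s,\gamma+7n/P)$.
\end{lemma}

\begin{proof}
Put $a=Ks-4\eps n$ and let $P'\geq1$. Outside a set of measure $P'e^{-s}$, none of the points $x+j\alpha$, $0\leq j<P'$, lies in $\cE(F;a,\gamma,P)$. Fix such an $x$ and $N\leq P'$.

By \eqref{eq:compare}, $u^F$ and $u^G$ differ by at most $e^{-\eps n}$ on intervals which start in $[0,P')$ and have length between $n$ and $2n$. In particular $[0,P')$ is regular for both cocycles.

If $N<n$, subadditivity gives $u_N^G\geq u_n^G-\eps n-\log C_0\geq-a-4\eps n=-Ks$.

If $N\geq n$, cover $[0,N)$ by $j+1$ intervals of length between $n$ and $P$, consecutive ones overlapping in exactly $n$ sites. We can do this with $j\leq N/(P-n)\leq2N/P$. Applying \eqref{eq:AP} $j$ times,
\[
u_N^F\geq-(j+1)a-\gamma(N+jn)-j(n+1)\geq-a-\gamma N-6nN/P .
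\]
By \eqref{eq:slide}, $|u_N^F-u_N^G|\leq2N(e^{-\eps n}+e^{-s})\leq nN/P$, and the lemma follows.
\end{proof}

From now on $s_k=(1+\beta)^ks_0$ with $s_0$ large, and $n_k,h_k,Q_k$ are the attached values. We put
\[
\delta_k=e^{-s_1}h_k^r .
\]
By \eqref{eq:par1}, $\delta_k\leq\exp(-Ks_{k+1}-8\eps n_{k+1})$. The next lemma uses all the previous scales at once. This is what gives the sharp threshold for $r$.

\begin{lemma}\label{lem:sens}
Let $F,G\in\cC$ with $\|F-G\|_0\leq\delta_k$. Assume that $F$ satisfies $LD(s_j,2\eps)$ for $1\leq j\leq k+1$. Then for $n_{k+1}\leq N\leq2n_{k+1}$,
\[
|\ell^F_N-\ell^G_N|\leq Cs_{k+1}^2e^{-s_{k+1}}.
\]
\end{lemma}

\begin{proof}
Let $\cE_j=\cE(F;Ks_j,2\eps,N)$, so that $|\cE_j|\leq Ne^{-s_j}$. Outside $\cE_j$ we may use \eqref{eq:compare} at the scale $s_{k+1}$, with $a=Ks_j$. Splitting $\T$ according to the least $j$ with $x\notin\cE_j$, we get
\[
\int|u_N^F-u_N^G|\leq\delta_ke^{7\eps n_{k+1}}\Big(e^{Ks_1}+N\sum_{j=2}^{k+1}e^{Ks_j-s_{j-1}}\Big)+2N^2e^{-s_{k+1}} .
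\]
Since $K>1$, the numbers $(K-1)s_1$ and $Ks_j-s_{j-1}$ are at most $Ks_{k+1}-s_k$. By \eqref{eq:par1}, the first term is thus at most $N(k+1)e^{-s_{k+1}}$. Finally $k+1\leq s_{k+1}$.
\end{proof}

\section{Inductive lemma}\label{sec:key}

\begin{lemma}\label{lem:key}
Let $B$ be a trigonometric polynomial with $B^y\in\cC$ for $|y|\leq h$, and let $0\leq\gamma\leq2\eps$. Suppose that
\begin{enumerate}
\item the set $\Omega=\{x+iy:\ |y|\leq h,\ x\in\cE(B^y;Ks,\gamma,Q)\}$ has area at most $2Qhe^{-s}$;
\item $\Delta_h\ell_Q^B\leq2\pi D_1hQ$.
\end{enumerate}
Then, with $P=\lfloor\eta Q\rfloor$, we have for every $|y|\leq h_+$
\[
|\cE(B^y;Ks_+-4\eps n_+,\gamma,P)|\leq e^{-s_+}.
\]
\end{lemma}

\begin{proof}
Put $R=\eta h/2$, so that $h_+\leq R$. Let $\mathcal J$ be the set of integers $j$ with $n\leq j\leq Q-P-n$. Then $\#\mathcal J\geq(1-2\eta)Q$. For $N\leq P$ define
\[
W=\frac1{\#\mathcal J}\sum_{j\in\mathcal J}u_{[-j,Q-j)},\qquad
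Y_N=\frac1{\#\mathcal J}\sum_{j\in\mathcal J}\big(u_{[-j,0)}+u_{[N,Q-j)}\big).
\]
Both functions are subharmonic, and are bounded in modulus by $Q$ on $|\im z|\leq h$. By subadditivity,
\begin{equation}\label{eq:WY}
u_N\geq W-Y_N .
\end{equation}

\textbf{Riesz mass of $W$.} By \eqref{eq:mass} and assumption 2,
\[
\mu_Q(\{|\im\zeta|\leq2R\})\leq D_1Q/(1-\eta).
\]
Let $|\im z|\leq R$. The discs $\DD(z-j\alpha,R)$, $j\in\mathcal J$, lie in this strip. They are disjoint, because $1/\Psi(Q)\geq e^{-s/2}>2R$. Hence the Riesz measure $\nu$ of $W$ satisfies
\begin{equation}\label{eq:nu}
\nu(\DD(z,R))\leq D_2,\qquad\nu(\{|\im\zeta|\leq2R\})\leq D_2Q .
\end{equation}

\textbf{Means of $W-Y_N$.} Suppose that $|\im\zeta|\leq h$ and that $\zeta+k\alpha\notin\Omega$ for all $|k|\leq Q$. Then $[-Q,Q)$ is regular at $\zeta$. For $j\in\mathcal J$, apply \eqref{eq:AP} to the triples $(-j,-n,Q-j)$ and $(-n,N,Q-j)$:
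\begin{align*}
u_{[-j,Q-j)}-u_{[-j,0)}-u_{[N,Q-j)}&\geq u_{[-n,N+n)}-u_{[-n,0)}-u_{[N,N+n)}-2e^{-s}\\
&\geq-Ks-\gamma N-7\eps n .
\end{align*}
The remaining points $\zeta$ form a set of area at most $6Q^2he^{-s}$. Their contribution to the mean of $|W-Y_N|$ over $\DD(z,R)$ is at most $CQ^3e^{-s}/h\leq Cs^6e^{-\sqrt s}$. Therefore
\[
\langle W-Y_N\rangle_{z,R}\geq-Ks-\gamma N-8\eps n .
\]

\textbf{Conclusion.} We have $Y_N(z)\leq\langle Y_N\rangle_{z,R}$. Together with \eqref{eq:WY} and Lemma \ref{lem:potential}, this gives
\[
u_N(z)\geq-Ks-\gamma N-8\eps n-\Phi_R(z)\qquad(N\leq P,\ |\im z|\leq R),
\]
where $\Phi_R$ does not depend on $N$. By \eqref{eq:nu}, Lemma \ref{lem:potential} and Markov's inequality,
\[
\big|\{x:\ \Phi_R(x+iy)>D_3(\beta s+2\sqrt s)\}\big|\leq CQRe^{-\beta s-2\sqrt s}\leq e^{-s_+}.
\]
We conclude with \eqref{eq:par2}.
\end{proof}

\section{Inductive step}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
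\textbf{Smallness of the perturbation.} Choose $s_0$ large such that (T1) and (T2) hold at $s_0$. Put
\[
\gamma_0=\eps,\qquad\gamma_{k+1}=\gamma_k+7n_{k+1}/\lfloor\eta Q_k\rfloor .
\]
By Lemma \ref{lem:brjuno}, $\gamma_k\leq2\eps$ for all $k$. Given $(\alpha',A')\in BR(\Psi)\times C^r$, we work over $\alpha'$ and set
\[
B_k=J_{h_k}A',\qquad d_k=\frac{\Delta_{h_k}\ell^{B_k}_{Q_k}}{2\pi h_kQ_k},\qquad
\cF_k=\{A'\}\cup\{B_j^y:\ j\geq k,\ |y|\leq h_j\}.
\]
In this section the index of $B_k$ labels the approximation. The families $\cF_k$ decrease with $k$. If $s_0$ is large, and $(\alpha',A')$ is then taken close enough to $(\alpha,A)$, the following hold.
\begin{itemize}
\item[(i)] $\cF_0\subset\cC$.
\item[(ii)] $\|A'-B_k^0\|_0\leq\delta_k$, and $\|B_j^y-B_k^y\|_0\leq\delta_k$ for $j\geq k$ and $|y|\leq h_j$.
\item[(iii)] $B_0$ satisfies assumption 1 of Lemma \ref{lem:key} with $(s_0,\gamma_0)$, and $d_0\leq(D+D_1)/2$.
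\end{itemize}
Indeed, (i) follows from \eqref{eq:smooth}. So does (ii), since the norms in question are at most
\[
Ch_k^{r+3}\|A\|_{C^{r+3}}+Ch_k^r\|A'-A\|_{C^r}
\]
and $s_1\leq2s_0$. For (iii), the finitely many functions $u_N^{B_0}$, $N\leq Q_0$, depend continuously on $(\alpha',A')$, uniformly on the strip, and $K>D$.

\medskip
\textbf{Iteration.} We prove by induction on $k$ that $B_k$ satisfies the assumptions of Lemma \ref{lem:key} with $(s_k,\gamma_k)$, and that every element of $\cF_j$ satisfies $LD(s_j,\gamma_j)$ for $1\leq j\leq k$. The case $k=0$ is (iii).

Assume this for $k$, and write $s=s_k$ and $B=B_k$. We apply Lemma \ref{lem:key}, and then Lemma \ref{lem:transfer} at the scale $s_+$. It follows that every $G\in\cC$ within $\delta_k$ of some $B^y$, $|y|\leq h_+$, satisfies $LD(s_{k+1},\gamma_{k+1})$. This covers the maps $B^y$ themselves and, by (ii), all of $\cF_{k+1}$. Integrating in $y$, we obtain assumption 1 for $B_{k+1}$.

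It remains to bound $d_{k+1}$. For $|y|\leq h_+$, Lemma \ref{lem:affine} applies to $B^y$ and $B_{k+1}^y$ at the scale $s_+$, and Lemma \ref{lem:sens} compares them at the lengths $n_+$ and $n_++1$. With $b=\ell^B_{n_++1}-\ell^B_{n_+}$, we get on $[-h_+,h_+]$
\begin{align*}
\ell^{B_{k+1}}_{Q_+}&=\ell^B_{n_+}+(Q_+-n_+)b+O(s_+^8e^{-s_+}),\\
\ell^B_Q&=\ell^B_{n_+}+(Q-n_+)b+O(s_+^8e^{-s_+}).
\end{align*}
We eliminate $b$. With $\lambda=(Q_+-n_+)/(Q-n_+)\geq1$,
\[
\ell^{B_{k+1}}_{Q_+}=\lambda\,\ell_Q^B-(\lambda-1)\,\ell^B_{n_+}+O(Q_+s_+^8e^{-s_+}).
\]
Now apply $\Delta_{h_+}$. By \eqref{eq:mass}, $\Delta_{h_+}\ell^B_{n_+}\geq0$ and $h_+^{-1}\Delta_{h_+}\ell_Q^B\leq h^{-1}\Delta_h\ell^B_Q$. Hence
\[
d_{k+1}\leq\frac{Q_k}{Q_k-n_{k+1}}\,d_k+Cs_{k+1}^8e^{-\sqrt{s_{k+1}}}.
\]
The same inequality holds at all earlier steps. The sums $\sum n_{j+1}/Q_j$ and $\sum s_j^8e^{-\sqrt{s_j}}$ tend to $0$ as $s_0\to\infty$. So $d_{k+1}\leq D_1$ if $s_0$ is large, independently of $k$. This closes the induction.

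\medskip
\textbf{Large deviations.} We now know that $A'$ satisfies $LD(s_k,2\eps)$ for all $k\geq1$. For large $N$, choose $k$ with $Ks_k\leq\eps N<Ks_{k+1}$. Then
\[
|\{x:\ \log\|A'_N(x)\|<-3\eps N\}|\leq Ne^{-\eps N/2K}.
\]
With \eqref{eq:class}, this is \eqref{eq:LDT} with $3\eps$ in place of $\eps$.

\medskip
\textbf{H\"older continuity.} Let $b_k(A')=\ell^{A'}_{n_k+1}-\ell^{A'}_{n_k}$. Lemma \ref{lem:affine} at the scale $s_k$, with $N=n_{k+1}$ and $N=n_{k+1}+1$, gives $|b_{k+1}-b_k|\leq Cs_k^4e^{-s_k}$. With $N=n_k^2$, it shows that the limit of $b_k$ is $L(\alpha',A')$. Thus
\[
|L(\alpha',A')-b_k(A')|\leq Cs_k^4e^{-s_k}.
\]
If $\delta_{k+1}<\|A'-A''\|_0\leq\delta_k$, we compare $b_{k+1}(A')$ and $b_{k+1}(A'')$ by Lemma \ref{lem:sens}, and obtain
\[
|L(\alpha',A')-L(\alpha',A'')|\leq Cs_{k+1}^4e^{-s_{k+1}}\leq Ch_{k+1}\leq Ce^{s_1}\|A'-A''\|_0^{1/r}.
\]
Since $L$ is bounded on the neighbourhood, this proves \eqref{eq:holder}.
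\end{proof}

\section{Analytic cocycles}\label{sec:analytic}

\begin{proposition}\label{prop:analytic}
Let $\alpha\in BR(\Psi)$ and let $A$ be analytic with $L_1>L_2$. Then $(\alpha,A)$ is tame of order $D$ for every $D>\max(1,\acc(\alpha,A))$.
\end{proposition}

\begin{proof}
Normalize $L(\alpha,A)=0$, write $L(y)=L(\alpha,A^y)$, and fix $\acc(\alpha,A)<D_0<D'<D''<D$. Choose $\rho>0$ so small that $L(y)>-1$ for $|y|\leq\rho$ and $\Delta_\rho L<2\pi D_0\rho$. Then $u_q^A(z)/q\to L(\im z)$ in $L^1$ on each line $|\im z|\leq\rho$, hence on the whole strip. For all large $q$ we get
\begin{equation}\label{eq:anmass}
\Delta_t\ell_q^A\leq2\pi D_0tq\qquad(0<t\leq\rho).
\end{equation}

\textbf{Negative moments.} Given $\eps>0$, we claim that there are $C,w>0$ such that
\begin{equation}\label{eq:moment}
\int_\T e^{-u_N^A(x+iy)/D''}dx\leq Ce^{\eps N/2D''}\qquad(N\geq1,\ |y|\leq w).
\end{equation}
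Fix an integer $T\geq2$ with $D_0T/(T-1)<D'$, and put $\xi=\eps/(10T)$. Take $w$ so small that $|L(y)|\leq\xi$ and $u_j^A\leq\xi j+C$ for $|y|\leq2w$ and all $j$, and that
\[
\frac{D_0T}{(T-1)(1-2w/\rho)}\leq D',\qquad2D'\int_0^w\frac{dt}{t\,\Psi^{-1}(1/2t)}\leq\xi .
\]
The last condition can be met by Lemma \ref{lem:brjuno}. It is enough to prove \eqref{eq:moment} for large $N$. Let $q=TN$ and
\[
W(z)=\frac1{q-N}\sum_{j=0}^{q-N-1}u_q^A(z-j\alpha),
\]
with Riesz measure $\nu$. Let $|\im z|\leq w$. Subadditivity gives $u_N^A(z)\geq W(z)-\xi q-2C$. The convergence in $L^1$ gives $\langle W\rangle_{z,w}\geq-2\xi q$.

By \eqref{eq:mass} and \eqref{eq:anmass}, $\mu_q(\{|\im\zeta|\leq2w\})\leq D'(q-N)$. Put $R=1/(2\Psi(q))$. The discs $\DD(z-j\alpha,t)$, $0\leq j<q$, are disjoint if $t\leq R$. If $R\leq t\leq w$, two of them can meet only when their indices differ by more than $\Psi^{-1}(1/2t)$. Therefore
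\[
\nu(\DD(z,R))\leq D',\qquad\nu(\DD(z,t))\leq\frac{2D'q}{\Psi^{-1}(1/2t)}\quad(R\leq t\leq w),
\]
and $\Phi_w(z)\leq\Phi_R(z)+\xi q$. The first part of Lemma \ref{lem:potential}, with radius $w$, now gives
\[
u_N^A(z)\geq-4\xi TN-2C-\Phi_R(z).
\]
Its second part, with radius $R$, gives $\int e^{\Phi_R/D''}dx\leq Cq$. This proves \eqref{eq:moment}.

\medskip
\textbf{Conclusion.} We apply Markov's inequality to \eqref{eq:moment} and sum over $N$. For $|y|\leq w$ and large $s$,
\[
|\cE(A^y;Ds-1,\eps,Q)|\leq Ce^{-Ds/D''}\leq\tfrac12e^{-s}.
\]
On $|\im z|\leq h$ we have $\|J_hA-A\|\leq Ce^{-c/h}$, so that $|u_N^{J_hA}-u_N^A|\leq h^2$ for $N\leq s^2$. Hence (T1) holds, and (T2) follows from \eqref{eq:anmass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Part 1 follows from Proposition \ref{prop:analytic} and Theorem \ref{thm:tame}.

For part 2, if $L_p>L_{p+1}$ at $(\alpha,A)$, then part 1 applies to $\wedge^pA$, so $L^p$ is continuous at $(\alpha,A)$. Between two consecutive such indices, where we also count $p=0$, the function $p\mapsto L^p(\alpha,A)$ is affine. For every cocycle $p\mapsto L^p$ is concave. So the intermediate $L^p$ are lower semicontinuous at $(\alpha,A)$, and they are always upper semicontinuous. Beyond the last such index, $L^p(\alpha,A)=-\infty$, and upper semicontinuity shows that the remaining exponents tend to $-\infty$.
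\end{proof}

\section{Almost every energy}\label{sec:ae}

Let $\alpha\in DC(\kappa,\tau)$ and $V\in C^\infty(\T,\R)$. We denote by $\cN$ the density of states measure. It has no atoms, its support is $\Sigma$, and $L(E)=\int\log|E-E'|\,d\cN(E')$ by the Thouless formula; see \cite{D}. Let $H_N(x)$ be the restriction of $H_{V,\alpha,x}$ to $[0,N)$.

\begin{lemma}\label{lem:equi}
There are $\sigma,C>0$ such that, for all $x$, all $N$ and all Lipschitz functions $\varphi$,
\[
\Big|\frac1N\tr\varphi(H_N(x))-\int\varphi\,d\cN\Big|\leq CN^{-\sigma}\operatorname{Lip}(\varphi).
\]
\end{lemma}

\begin{proof}
Assume $\operatorname{Lip}(\varphi)=1$ and $\varphi(0)=0$. On an interval containing all the spectra, $\varphi$ is within $C/d$ of a polynomial $p$ of degree $d$. Let $G(x)$ be the $(0,0)$ entry of $p(H_{V,\alpha,x})$. Then $\int G=\int p\,d\cN$ and
\[
\tr p(H_N(x))=\sum_{j<N}G(x+j\alpha)+O(d).
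\]
Expanding $p$ in Chebyshev polynomials shows that $\operatorname{Lip}(G)\leq Cd^3$. The discrepancy of $(j\alpha)_{j<N}$ is $O(N^{-1/2\tau})$. By Koksma's inequality, the total error is at most $C(1/d+d/N+d^3N^{-1/2\tau})$. We take $d=\lceil N^{1/8\tau}\rceil$.
\end{proof}

The next lemma bounds the size of the clusters of eigenvalues near a typical energy, for all phases simultaneously.

\begin{lemma}\label{lem:mult}
Let $\rho=\kappa Q^{-\tau}$. Let $m_Q(E)$ be the largest number of eigenvalues of $H_N(x)$ in $[E-\rho,E+\rho]$, over all $x\in\T$ and $N\leq Q$. Then
\[
\int_\R(m_Q(E)-4)_+\,dE\leq4\|V'\|_0+6.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ equal $1$ on $[-1,1]$, vanish outside $[-2,2]$, and be affine in between. The ordered eigenvalues $\lambda_k(x)$ of $H_{2Q}(x)$ are $\|V'\|_0$-Lipschitz. So $G_E(x)=\sum_k\varphi((\lambda_k(x)-E)/\rho)$ satisfies
\[
\iint G_E\,dx\,dE=6\rho Q,\qquad\iint|G_E'|\,dx\,dE\leq4Q\|V'\|_0 .
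\]
Let $(x,N)$ realize $m_Q(E)$. For $0\leq j<Q$, the matrix $H_{2Q}(x-j\alpha)$ has $H_N(x)$ as a direct summand, up to a perturbation of rank at most $4$. Hence $G_E(x-j\alpha)\geq m_Q(E)-4$. These $Q$ points are the centres of disjoint intervals of length $\rho$. Thus
\[
Q(m_Q(E)-4)\leq\int|G_E'|\,dx+\rho^{-1}\int G_E\,dx ,
\]
and we integrate in $E$.
\end{proof}

Put $B=J_hS_E^V=S_E^{J_hV}$. Let $\tilde H_N(z)$ be the matrix obtained from $H_N$ by replacing $V(x+j\alpha)$ with $J_hV(z+j\alpha)$. For $X\in M_2(\C)$, let $I(X)$ be the mean of $\log|w^TXv|$ over the real unit vectors $v,w$.

By Jensen's formula, the mean of $\log|w^Ta|$ equals $\log\max_\pm|a_1\pm ia_2|-\log2$ for $a\in\C^2$. This is at least $\log(\|a\|/2)$, with equality for real $a$. Applying it twice gives the first relation below. The second is a formula of \cite{AB}:
\begin{equation}\label{eq:I}
I(X)\geq\log\frac{\|X\|}4,\qquad I(X)=\log\frac{\|X\|+\|X\|^{-1}}4\quad\text{if }X\in SL(2,\R).
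\end{equation}

\begin{lemma}\label{lem:Gamma}
Let $\Gamma_s(E)=\Delta_hf$, where $f(y)=\int_\T I(B_Q(x+iy))\,dx$. Then $\Gamma_s\geq0$ and $\int_\R\Gamma_s\,dE\leq ChQ$.
\end{lemma}

\begin{proof}
Fix $v,w$ with $v_1w_1\neq0$. Then $w^TB_Q(z)v=v_1w_1\det(E-H^{v,w}(z))$, where $H^{v,w}$ is $\tilde H_Q$ with real constants added to its first and last diagonal entries. For $|\im z|\leq h$, the numerical range of $H^{v,w}(z)$ lies in $|\im\lambda|\leq Ch$, and so do its eigenvalues.

For all but finitely many $E$, the function $y\mapsto\int\log|\det(E-H^{v,w}(x+iy))|\,dx$ is finite and convex. Its second difference is thus nonnegative. Uniformly for bounded $\lambda$, as $T\to\infty$,
\[
\int_{-T}^T\log|E-\lambda|\,dE=2T\log T-2T+\pi|\im\lambda|+o(1).
\]
So the integral in $E$ of this second difference is at most $ChQ$, with $C$ independent of $v,w$. It remains to average over $v,w$.
\end{proof}

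\begin{proof}[Proof of Theorem \ref{thm:ae}]
Let $s$ run through the integers. Let $\varpi$ be the measure of mass $5$ on $|\im z|\leq h$ given by $h^{-1}$ times the area, plus the length on the three lines $\im z=0,\pm h$. Let $\Omega_s(E)$ be the set of $z$ in this strip such that some $\tilde H_N(z)$, $N\leq Q$, has an eigenvalue within $e^{-2s}$ of $E$. Then $\int\varpi(\Omega_s(E))\,dE\leq10Q^2e^{-2s}$.

Almost every $E$ has the following three properties.
\begin{itemize}
\item By the Borel--Cantelli lemma, $\varpi(\Omega_s(E))\leq e^{-s}$ for all large $s$.
\item By Lebesgue's differentiation theorem, $\cN([E-t,E+t])\leq C_Et$ for all $t>0$.
\item By Lemmas \ref{lem:mult} and \ref{lem:Gamma} and Fatou's lemma, there is $D\geq1$ such that $2m_Q(E)\leq D$ and $\Gamma_s(E)\leq DhQ$ for infinitely many $s$.
\end{itemize}
Fix such an $E$ with $L=L(E)>0$. Let $0<\eps<\min(1,L)/4$, and let $s$ be large and as in the third property. We check (T1) and (T2) for $e^{-L}B$. Theorem \ref{thm:tame} will then conclude the proof.

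\medskip
\textbf{Proof of (T1).} Lengths $N<s$ need no attention, since $u_N\geq-N$. Let $s\leq N\leq Q$, and let $z=x+iy$ be a point of the strip outside $\Omega_s(E)$. Denote the eigenvalues of $H_N(x)$ by $\lambda_k$.

Put $t=N^{-\sigma/2}$. We apply Lemma \ref{lem:equi} to $\log\max(|\cdot-E|,t)$ and to a bump function of width $t$. With the Thouless formula, this gives
\[
\sum_k\log\max(|\lambda_k-E|,t)\geq NL-CN^{1-\sigma/2},\qquad\#\{k:\ |\lambda_k-E|\leq t\}\leq CN^{1-\sigma/2}.
\]
Since $\log(1/\rho)\leq C\log N$, it follows that
\[
\sum_{|\lambda_k-E|>\rho}\log|\lambda_k-E|\geq NL-\eps N/2.
\]

We have $\|\tilde H_N(z)-H_N(x)\|\leq Ch$, and $H_N(x)$ is self-adjoint. Following the spectrum along the segment between the two matrices, we can label the eigenvalues $\tilde\lambda_k$ of $\tilde H_N(z)$ so that $|\tilde\lambda_k-\lambda_k|\leq CNh$. Replacing $\lambda_k$ by $\tilde\lambda_k$ changes the last sum by $O(N^2h/\rho)=o(1)$. At most $D/2$ indices are left out of this sum, and for each of them $|\tilde\lambda_k-E|\geq e^{-2s}$. Therefore
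\begin{equation}\label{eq:aeLD}
\log\|B_N(z)\|\geq\log|\det(E-\tilde H_N(z))|\geq NL-\eps N-Ds ,
\end{equation}
which proves (T1).

\medskip
\textbf{Proof of (T2).} We use \eqref{eq:aeLD} with $N=Q$ on the three lines, together with $\|B_Q\|\geq1$. For $y=0,\pm h$ this gives
\[
\ell_Q^{e^{-L}B}(y)=\int\log\|B_Q(x+iy)\|\,dx-QL+O(Qe^{-s}),\qquad\int\|B_Q(x)\|^{-2}dx\leq2e^{-s}.
\]
By \eqref{eq:I}, $\Delta_h\ell_Q^{e^{-L}B}\leq\Gamma_s(E)+O(Qe^{-s})\leq2\pi DhQ$.
\end{proof}

\section{Elimination of double resonances}

This section follows the scheme of Bourgain and Goldstein \cite{BG}. Since the deviation sets are exponentially small, we can afford polynomial approximations of exponentially large degree.

\begin{proposition}\label{prop:loc}
Let $V\in C^\infty(\T,\R)$, let $\cD\subset DC(\kappa,\tau)$ be closed, and let $J$ be a compact interval. Assume that there are $L_0,c,C>0$ such that $A=S_E^V$ satisfies, for all $\alpha\in\cD$, $E\in J$ and $n\geq1$,
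\begin{equation}\label{eq:loc}
\|A_n\|_0\leq Ce^{1.01L_0n},\qquad|\{x:\ \|A_n(x)\|<e^{0.99L_0n}\}|\leq Ce^{-cn}.
\end{equation}
Then for almost every $(\alpha,x_0)\in\cD\times\T$, the spectrum of $H_{V,\alpha,x_0}$ in the interior of $J$ is pure point, with exponentially decaying eigenfunctions.
\end{proposition}

\begin{proof}
By Schnol's theorem (see \cite{D}), it suffices to prove exponential decay for the solutions of $H_{V,\alpha,x_0}\psi=E\psi$ with $E$ interior to $J$, $|\psi(k)|\leq C_\psi(1+|k|)$ and $|\psi(0)|^2+|\psi(1)|^2=1$. Fix $\xi>0$ small in terms of $c,L_0,\tau$, and let $n$ be large.

Call a site $k$ \emph{good} if $\|A_n(x_0+(k-\lfloor n/2\rfloor)\alpha)\|\geq e^{0.97L_0n}$. The entries of this matrix are, up to sign, determinants of restrictions of $E-H$. So Cramer's rule and the upper bound in \eqref{eq:loc} give, at a good site,
\begin{equation}\label{eq:green}
|\psi(k)|\leq e^{-L_0n/3}\max_{|k'-k|\leq n}|\psi(k')| .
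\end{equation}

Since $V$ is smooth, there is a real trigonometric polynomial $\tilde V$ of degree at most $e^{\xi n}$ with $\|V-\tilde V\|_0\leq e^{-L_0n}$, whose transfer matrices satisfy $\|\tilde A_n-A_n\|_0\leq1$. With the Hilbert--Schmidt norm, let
\[
\mathcal B=\{(\alpha,x,E)\in[0,1)\times\T\times J:\ \|\tilde A_n(x-\lfloor n/2\rfloor\alpha)\|_{HS}\leq e^{0.98L_0n}\}.
\]
For $\alpha\in\cD$, each section of $\mathcal B$ in the variable $x$ has measure at most $Ce^{-cn}$ and at most $Cne^{\xi n}$ components. If $E'\in J$, $|E-E'|\leq e^{-L_0n/4}$ and $(\alpha,x_0+k\alpha,E')\notin\mathcal B$, then $k$ is good, by telescoping and \eqref{eq:loc}.

\medskip
\textbf{Elimination of the energy.} By the Diophantine condition, each component of a section contains at most one of the points $x_0+k\alpha$, $|k|\leq e^{2\xi n}$. So there is $2\leq j\leq e^{2\xi n}$ such that both $j$ and $-j$ are good. By \eqref{eq:green}, the restriction of $H_{\tilde V,\alpha,x_0}$ to $(-j,j)$ has an eigenvalue $E'$ with $|E-E'|\leq e^{-L_0n/4}$.

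Let $S$ be the set of $(\alpha,x)$ such that $(\alpha,x,E')\in\mathcal B$ for some eigenvalue $E'$ of one of these restrictions, $j\leq e^{2\xi n}$. It does not depend on $E$ or $\psi$, and $k$ is good whenever $(\alpha,x_0+k\alpha)\notin S$. Moreover $|S\cap(\cD\times\T)|\leq e^{-cn/2}$.

For fixed $x$ and $j$, the conditions on $(\cos2\pi\alpha,\sin2\pi\alpha,E')$ are a bounded number of polynomial relations of degree $O(e^{5\xi n})$. They define a set with $O(e^{15\xi n})$ components \cite{BPR}. So $S^x=\{\alpha:(\alpha,x)\in S\}$ is a union of at most $e^{18\xi n}$ intervals.

\medskip
\textbf{Elimination of frequencies.} For $t>0$, let $\cD_t$ be the set of $\alpha\in\cD$ such that $|\cD\cap U|\geq|U|/2$ for every interval $U\ni\alpha$ of length at most $t$. Almost every point of $\cD$ lies in some $\cD_t$. Put $N=e^{20\xi n}$, $\vartheta=e^{-cn/4}$ and
\[
\mathcal Z_n=\{\alpha\in\cD_t:\ (\alpha,x_0+k\alpha)\in S\text{ for some }N\leq|k|\leq N^2\}.
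\]
Let $X$ be the set of $x$ such that $|S^x\cap\cD|>\vartheta$, or $\operatorname{dist}(q(x-x_0),\Z)\leq2N^4\vartheta$ for some $1\leq q\leq2N^2$. Then $|X|\leq9N^6\vartheta$.

Let $x\notin X$. A component of $S^x$ which meets $\cD_t$ has length at most $2\vartheta$. Suppose that it contains $(x-x_0+p)/k$ and $(x-x_0+p')/k'$, where $p,p'\in\Z$ and $N\leq|k|,|k'|\leq N^2$. Then $\operatorname{dist}((k-k')(x-x_0),\Z)\leq2N^4\vartheta$. This forces $k=k'$, and then $p=p'$.

So there are at most $e^{18\xi n}$ pairs $(k,\alpha)$ with $\alpha\in S^x\cap\cD_t$ and $x_0+k\alpha=x$. The changes of variables $x=x_0+k\alpha$ now give
\[
|\mathcal Z_n|\leq2N^2|X|+e^{18\xi n}/N ,
\]
which is summable in $n$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $(\alpha,x_0)$ and every solution $\psi$ as above, all sites with $N\leq|k|\leq N^2$ are good once $n$ is large.

For $2N\leq|k|\leq N^2/2$, we iterate \eqref{eq:green} $\lfloor|k|/2n\rfloor$ times and get $|\psi(k)|\leq e^{-L_0|k|/7}$. As $n$ varies, these ranges cover all large $|k|$.
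\end{proof}

\section{Almost reducibility and the spectral dichotomy}\label{sec:final}

We use three known results. For an analytic potential, an energy is \emph{subcritical} if $L(\alpha,S_E^V(\cdot+iy))=0$ for all small $y$. The pair $(\alpha,V)$ is \emph{acritical} if every real energy with $L(E)=0$ is subcritical.

\begin{itemize}
\item[(A)] (Avila \cite{A1}, Main Theorem.) Let $(c_k)$ be positive and exponentially decaying. Let $\mathbb P$ be the law of $w=\sum_{k\geq1}c_k\,2\operatorname{Re}(t_ke^{2\pi ikx})$, where the $t_k$ are independent and uniform in the unit disc. For every irrational $\alpha$ and every analytic $v$, the pair $(\alpha,v+w)$ is acritical for $\mathbb P$-almost every $w$.

\item[(B)] (Avila \cite{A2}, Theorem 1.) At a subcritical energy, there are analytic maps $Z_j:\R\to SL(2,\R)$, with $Z_j(x+1)=\pm Z_j(x)$, such that $Z_j(\cdot+\alpha)^{-1}S_E^VZ_j$ converges to a constant uniformly on a strip.

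\item[(C)] (\cite{CCYZ}, Theorem 1.1; \cite{CG}, Proposition 3.1 and Theorem 1.3.) Given $\kappa,\tau,l$, there is $k$ with the following property. For every $A_*\in SL(2,\R)$ there is $\epsilon(A_*)>0$ such that, if $\alpha\in DC(\kappa,\tau)$ and $\|A-A_*\|_{C^k}<\epsilon(A_*)$, then the $SL(2,\R)$-cocycle $(\alpha,A)$ is $C^l$-almost reducible, and $L(\alpha,\cdot)$ is continuous at $A$ in the $C^0$ topology. If moreover the fibered rotation number $\phi$ satisfies
\begin{equation}\label{eq:rot}
\inf_{j\in\Z}\,(1+|j|)^\tau\operatorname{dist}(2\phi-j\alpha,\Z)>0,
\end{equation}
then $(\alpha,A)$ is conjugate to a constant by a continuous map on $\R/2\Z$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Fix $\kappa,\tau,l$, and write $DC=DC(\kappa,\tau)$. We say that $(\alpha,V,E)\in DC\times\cX\times\R$ is
\begin{itemize}
\item of \emph{type P} if, on a neighbourhood of it, \eqref{eq:loc} holds with fixed constants and $L$ is H\"older continuous in the energy;
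\item of \emph{type R} if an analytic map $Z$ with $Z(x+1)=\pm Z(x)$ conjugates $(\alpha,S_E^V)$ into one of the balls in (C).
\end{itemize}
Both conditions are open. Let $\mathcal O$ be the set of $(\alpha,V)$ for which every energy with $|E|\leq\|V\|_0+2$ is of type P or R. By compactness, $\mathcal O$ is open in $DC\times\cX$.

\medskip
\textbf{Size of $\mathcal O$.} Let $V\in\cX$ be analytic and let $(\alpha,V)$ be acritical. Energies with $L(E)>0$ are of type P, by Theorem \ref{thm:analytic} and \eqref{eq:upper}. The others are of type R, by (B). So $(\alpha,V)\in\mathcal O$.

Trigonometric polynomials are dense in $\cX$, and $(c_k)$ can be chosen so that $\mathbb P$ is carried by any given neighbourhood of $0$ in $\cX$. By (A), for each $\alpha\in DC$ the open set $\{V:(\alpha,V)\in\mathcal O\}$ is therefore dense.

By (A) and Fubini's theorem, the function $V\mapsto|\{\alpha:(\alpha,V)\in\mathcal O\}|$ takes its maximal value $|DC|$ on a dense set. It is lower semicontinuous, so it takes this value on a dense $G_\delta$. The set in part 2 is the intersection of these sets for $\tau=2$, $1/\kappa\in\N$ and $l\in\N$.

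\medskip
\textbf{Almost reducible part.} Let $(\alpha,V)\in\mathcal O$, and let $O_P$ and $O_R$ be the open sets of energies of each type. We argue as in \cite{E}.

We have $\cN((-\infty,E])=1-2\phi(E)$, and this function sends $\cN$ to Lebesgue measure. So \eqref{eq:rot} holds for $\cN$-almost every $E$. Conjugation preserves \eqref{eq:rot}, since it changes $2\phi$ by an element of $\Z+\alpha\Z$. For such $E$ in $O_R$, the cocycle is thus conjugate to a constant, which must be elliptic. Hence the set
\[
G=\{E\in O_R:\ \sup_N\|(S_E^V)_N\|_0<\infty\}
\]
satisfies $\cN(O_R\setminus G)=0$.

As $\cN$ is the average of the spectral measures, these give no mass to $O_R\setminus G$ for almost every $x$. On $G$ they are absolutely continuous, because all solutions are bounded (see \cite{D}). Moreover $G$ is dense in $\Sigma\cap O_R$, and $L$ is continuous on $O_R$ by (C). So $L=0$ on $\Sigma\cap O_R$.

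\medskip
\textbf{Part with positive exponent.} On $O_P$, the exponent is positive and locally H\"older. The sets $\Sigma_0=\Sigma\cap O_R$ and $\Sigma_+=\Sigma\cap O_P$ are therefore disjoint. They are open in $\Sigma$ and cover it, so they are compact. Since $L$ is continuous outside $\Sigma$, we have proved (a) and (b).

Finally, for fixed $V$, the pairs $(\alpha,E)$ of type P are covered by countably many sets $\cD\times\operatorname{int}J$ to which Proposition \ref{prop:loc} applies. This proves (c).
\end{proof}

We end with a consequence for general cocycles.

\begin{corollary}[Open density of positive exponents]\label{cor:dense}
Let $\alpha$ be a Brjuno number. There is an open and dense subset of $C^\infty(\T,SL(2,\R))$ on which $L(\alpha,\cdot)$ is positive and locally H\"older continuous.
\end{corollary}

\begin{proof}
Analytic cocycles with positive exponent are dense among analytic cocycles \cite{A3}, hence dense in $C^\infty(\T,SL(2,\R))$. Take the union of the neighbourhoods given by Theorem \ref{thm:analytic} with $\eps=L/2$.
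\end{proof}

\end{document}
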